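\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Dt}{\mathcal D_t}
\newcommand{\dt}{\Delta t}
\newcommand{\ut}{\widetilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\tr}{tr}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title[Einstein's viscosity law for a suspension with inertia]{Einstein's Viscosity Law for a 3D Nonlinear, Moving Boundary Problem describing a Suspension with Inertia}
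\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76T20, 74F10; Secondary 35Q30, 35B27}

\begin{abstract}
We consider $N$ neutrally buoyant rigid spheres of total volume $\phi$ that move freely in a three-dimensional periodic Navier--Stokes flow. The inertia of both the fluid and the spheres is retained. Initially the spheres are at least a fixed multiple of $N^{-1/3}$ apart, and the velocity is well prepared. We prove that if $\phi\log N$ is small, then a weak solution exists on any prescribed interval on which the particle-free flow is smooth, and no weak solution undergoes a collision there. Every weak solution agrees, to first order in $\phi$ and with an explicit error bound, with a Navier--Stokes flow of viscosity $1+\frac52\phi\rho$, where $\rho$ is the transported particle density. This extends the dynamic justification of Einstein's formula from quasi-static Stokes flow to the full Navier--Stokes equations. The proof uses operator splitting and an Arbitrary Lagrangian-Eulerian derivative of divergence-free test functions built on the current fluid domain.
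\end{abstract}

\maketitle

\section{Introduction}

We study the interaction between an incompressible, viscous fluid and a large number $N$ of rigid spheres of radius $r$. The fluid obeys the Navier--Stokes equations and the spheres obey Newton's laws. They are coupled along the current surfaces of the spheres, so the fluid domain is unknown.

Einstein \cite{Ein} predicted that spheres occupying a small volume fraction $\phi$ multiply the viscosity by $1+\frac52\phi$. The rigorous derivations known to us use the stationary Stokes equations for the fluid. The formula, however, is routinely inserted into the Navier--Stokes equations. We justify this: starting from the moving boundary problem with inertia, we recover the Navier--Stokes equations with Einstein's viscosity, up to an error
\[
C\phi\,\big(\phi+N^{-1/3}+\text{sampling error of the initial positions}\big).
\]
The particles need to be separated only at the initial time, the initial velocity is assumed to be well prepared, and $\phi$ may be as large as a small multiple of $1/\log N$. The precise statement is Theorem~\ref{main}.

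The main difficulty is to keep the particles apart. In Stokes flow the velocities are functions of the positions and can be estimated pointwise. With inertia they depend on the whole history of the flow, and for a weak solution we only have an energy inequality. An error $w$ in the velocity field may change the velocity of one particle by $r^{-1/2}\|w\|_{H^1}$. If $d\sim N^{-1/3}$ is the particle spacing, we therefore need an approximate solution whose \emph{total} error in the energy norm is much smaller than $r^{1/2}d$. For $\phi\sim1/\log N$, no fixed power of $\phi$ is that small.

For local existence we adapt the approach of \v Cani\'c, Gali\'c and Muha \cite{CGM} to fluid-mesh-shell interaction. They split the coupled problem into a structure and a fluid subproblem and keep every spatial operator on the current domain. The motion of the domain enters through an Arbitrary Lagrangian-Eulerian (ALE) time derivative and through divergence-free test functions that follow the geometry.

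For fixed $N$, Lie splitting with an ALE step produces a weak solution as long as the particles stay apart. To obtain estimates that are uniform in $N$, we then build a test function on the current domain \emph{of the weak solution itself}, from two subproblems. The first is a stationary problem near each sphere, which enforces rigidity and returns a smooth stress. The second is a Navier--Stokes problem driven by that stress. In their sum the viscous terms balance exactly, to all orders in $\phi$. The residual is inertial, and its main part is the ALE derivative of the near fields. We bound it by $(r^3d)^{1/2}$, which is far below $r^{1/2}d$. Separation of the particles follows, and averaging the stress gives the coefficient $\frac52$.

\section{Literature Review}

Weak solutions for finitely many rigid bodies in a Navier--Stokes fluid were constructed in \cite{DE,SST,Fei}, among other works. The splitting approach to moving boundary problems is due to Muha and \v Cani\'c \cite{MC13}. The associated compactness theory is in \cite{MC19}, and the version on the current domain that we follow is in \cite{CGM}.

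For a given configuration of particles in Stokes flow, Einstein's formula was proved in \cite{HM,NS,HW}. The separation hypotheses were weakened in \cite{GVHo,DG}, and higher-order corrections were obtained in \cite{GVHi,DG}.

The dynamics of many inertialess particles in Stokes flow was analyzed by Jabin and Otto \cite{JO}, H\"ofer \cite{Hof} and Mecherbet \cite{Mec}. The result closest to ours is that of H\"ofer and Schubert \cite{HS}. They derived the Einstein correction for sedimenting spheres, assuming initial distances of order $N^{-1/3}$ and $\phi\log N\to0$. We take from \cite{Hof,HS} this regime, together with the strategy of propagating the minimal distance and measuring the particle density in a Wasserstein metric. Non-spherical particles are treated in \cite{Due}, and small particle inertia in \cite{HS2}. The fluid has no inertia in any of these works.

With fluid inertia, a single shrinking body was shown to leave the limiting flow unchanged in \cite{LT,HI}. Feireisl, Roy and Zarnescu \cite{FRZ} proved the same for a cloud of bodies; see also \cite{BFRZ}. They allow general shapes, collisions and finite energy data, and they also correct test functions along the actual trajectories. Their number of bodies grows at most logarithmically in $1/r$, and no correction to the viscosity is identified. Under our more restrictive hypotheses on the data, $N$ may be of order $r^{-3}/|\log r|$. We know of no earlier derivation of Einstein's law for freely moving particles in a Navier--Stokes fluid.

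Three further ideas are borrowed. Representing particles by smoothed force dipoles is the basis of the numerical force-coupling method \cite{LM}. Energy estimates for the material derivative go back to Hoff \cite{Hoff}. The relative energy is the usual tool for weak-strong uniqueness; see \cite{MNR} for a rigid body.

\section{Model description}

\subsection{The fluid}
Let $\T=(\R/\mathbb Z)^3$, with distance denoted by $|x-x'|$. The particles are the balls $B_i(t)=B_r(x_i(t))$, $1\le i\le N$. We write
\[
X=(x_1,\dots,x_N),\qquad \sep X=\min_{i\ne j}|x_i-x_j|,\qquad \phi=N|B_r|.
\]
The fluid has unit density and viscosity. Outside the particles,
\begin{equation}\label{fluid}
\partial_tu+u\cdot\nabla u=\dv\sigma,\qquad \dv u=0,\qquad \sigma=2Du-pI,
\end{equation}
where $Du$ is the symmetric part of $\nabla u$. Our conventions are $(\nabla u)_{ab}=\partial_bu_a$ and $(\dv\sigma)_a=\partial_b\sigma_{ab}$.

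\subsection{The particles and the coupling}
The particles also have unit density. The \textbf{kinematic coupling condition} is
\begin{equation}\label{kin}
u=\dot x_i+\omega_i\times(x-x_i)\quad\text{on }\partial B_i(t),
\end{equation}
and we extend $u$ to $B_i(t)$ by this formula. With $n$ the normal pointing out of $B_i$, the \textbf{dynamic coupling condition} is
\begin{equation}\label{dyn}
|B_r|\,\ddot x_i=\int_{\partial B_i}\sigma n,\qquad
\tfrac25r^2|B_r|\,\dot\omega_i=\int_{\partial B_i}(x-x_i)\times\sigma n.
\end{equation}
The initial data are $X(0)=X^0$ and $u(0)=u_0\in\cV(X^0)$, where
\[
\cV(X)=\{\psi\in H^1(\T;\R^3):\ \dv\psi=0,\ D\psi=0\text{ in every }B_r(x_i)\}.
\]

\subsection{The dilute regime}
For a divergence-free $\xi\in H^1(\T)$, let $\Pi_X\xi$ minimize $\|\nabla(\psi-\xi)\|_2$ among all $\psi\in\cV(X)$ with the same mean as $\xi$. This is the Stokes flow obtained by inserting force-free and torque-free spheres into $\xi$.

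\begin{assumption}\label{A1}
The field $U\in C^\infty([0,T]\times\T)$ solves \eqref{fluid} on the whole torus, and $U_0=U(0)$. A number $\lambda>0$ and a bounded probability density $\rho_0$ on $\T$ are given.
\end{assumption}

The next two assumptions involve a small constant $\varepsilon_*=\varepsilon_*(U,T,\lambda)>0$, which will be decreased finitely many times.

\begin{assumption}\label{A2}
$N\ge2$, $\ \sep X^0\ge\lambda N^{-1/3}$, and $\ \phi\log N\le\varepsilon_*$.
\end{assumption}

\begin{assumption}[Well-prepared velocity]\label{A3}
$u_0\in\cV(X^0)$, and $\gamma:=\|u_0-\Pi_{X^0}U_0\|_2\le\varepsilon_*r^{1/2}N^{-1/3}$.
\end{assumption}

\begin{notation}
We set
\[
L=1+\|\nabla U\|_{L^\infty([0,T]\times\T)},\qquad d=\tfrac14\min\{1,\lambda e^{-LT}\}\,N^{-1/3}.
\]
Constants hidden in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $U,T,\lambda$, on the indices $k,p$ where they occur, and, in Section~\ref{sec:limit}, on $\|\rho_0\|_\infty$. Thus
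\[
Nd^3\sim1,\qquad (r/d)^3\sim\phi\lesssim\varepsilon_*,
\]
and we may assume $r\le d/4$. We write $\|\cdot\|_p$ for the spatial $L^p$ norm, $(\cdot,\cdot)$ for the $L^2$ product, and $\PP$ for the Leray projection.
\end{notation}

\section{The energy and weak solutions}

When \eqref{fluid} is multiplied by a field in $\cV(X(t))$, condition \eqref{dyn} converts the boundary terms into the inertia of the particles. In particular, smooth solutions satisfy $\frac12\frac{d}{dt}\|u\|_2^2+\|\nabla u\|_2^2=0$, with norms taken over the whole torus. This leads to the following definition, modeled on \cite{Fei}, which allows collisions.

\begin{defn}\label{def}
A weak solution of \eqref{fluid}--\eqref{dyn} on $[0,\tau]$ consists of a Lipschitz path $X$ with $X(0)=X^0$ and $\sep X\ge2r$, and a field $u\in L^\infty(0,\tau;L^2)\cap L^2(0,\tau;H^1)$, such that for almost every $t$ the following holds. We have $u(t)\in\cV(X(t))$, $\dot x_i(t)=|B_r|^{-1}\int_{B_i(t)}u(t)$,
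\begin{equation}\label{energy}
\tfrac12\|u(t)\|_2^2+\int_0^t\|\nabla u\|_2^2\le\tfrac12\|u_0\|_2^2,
\end{equation}
and
\begin{equation}\label{weak}
(u(t),\psi(t))-(u_0,\psi(0))=\int_0^t\!\!\int_{\T}\big[u\cdot(\partial_t\psi+u\cdot\nabla\psi)-\nabla u:\nabla\psi\big]
\end{equation}
for all divergence-free $\psi\in C^\infty([0,t]\times\T)$ such that $D\psi=0$ near $\bigcup_{i,\,s\le t}\{s\}\times\overline{B_i(s)}$.
\end{defn}

Fix $\chi\in C_c^\infty(B_d)$ with $\chi=1$ on $B_{d/2}$.

\begin{lemma}\label{density}
If $\sep X\ge2d$ on $[0,t]$, then \eqref{weak} extends to all $\psi\in W^{1,\infty}(0,t;L^2)\cap L^\infty(0,t;H^1)$ with $\psi(s)\in\cV(X(s))$ for $s\le t$.
\end{lemma}

\begin{proof}
For small $h>0$, the map $\Theta_h(s,x)=x-h\sum_i\chi(x-x_i(s))(x-x_i(s))$ is a diffeomorphism of $\T$. It sends $B_{r/(1-h)}(x_i)$ onto $B_i$ by a homothety. Hence $\psi_h=(\det\nabla\Theta_h)(\nabla\Theta_h)^{-1}\psi\circ\Theta_h$ is divergence-free and rigid on these larger balls. Since $\Theta_h\to\mathrm{id}$ in $W^{1,\infty}(0,t;C^2)$, we have $\psi_h\to\psi$ in $H^1((0,t)\times\T)$, with a uniform bound in $L^\infty(0,t;H^1)$. Extend $\psi_h$ constantly in time outside $[0,t]$ and mollify on a sufficiently small scale. This gives test functions as in Definition~\ref{def} that converge to $\psi$ in the same sense. Their gradients converge in $L^4(0,t;L^2)$, while $u\otimes u\in L^{4/3}(0,t;L^2)$. Thus every term of \eqref{weak} passes to the limit.
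\end{proof}

\section{Construction of the test functions}

\subsection{The subproblem for one particle}
For a divergence-free $\xi\in H^1(B_r)$, put $[\xi]=|B_r|^{-1/2}\|D\xi\|_{L^2(B_r)}$. The following lemma makes $\xi$ rigid by a local correction, whose viscous effect is exactly that of a smooth stress.

\begin{lemma}\label{cell}
There are linear maps $\xi\mapsto\cK\xi$ and $\xi\mapsto\cG\xi$, where $\cK\xi\in H^1(\R^3)$ is divergence-free, $\cG\xi$ is a smooth symmetric matrix field, and both are supported in $B_d$, with the following properties.
\begin{enumerate}
\item $D(\xi+\cK\xi)=0$ in $B_r$. Moreover, $\int\nabla\cK\xi:\nabla\psi=\int\cG\xi:\nabla\psi$ for every divergence-free $\psi\in H^1(B_d)$ with $D\psi=0$ in $B_r$.
\item With $y$ the variable in $\R^3$ and $1\le p<3/2$,
\begin{gather*}
\|\nabla\cK\xi\|_2\lesssim r^{3/2}[\xi],\qquad \|\cK\xi\|_2\lesssim r^{5/2}[\xi],\qquad\|\cK\xi\|_4\lesssim r^{7/4}[\xi],\\
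\|(r+|y|)\cK\xi\|_2\lesssim r^3d^{1/2}[\xi],\qquad \|\cK\xi\|_p\lesssim r^3d^{3/p-2}[\xi].
\end{gather*}
\item $\|\nabla^k\cG\xi\|_\infty\lesssim\phi\,d^{-k}[\xi]$ for $k\ge0$.
\item $\big|\int\cG\xi-5|B_r|A\big|\lesssim r^3([\xi-Ay]+\phi[\xi])$ for every symmetric trace-free matrix $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{The whole-space problem.} Let $\dot H^1_\sigma$ consist of the divergence-free fields in $L^6(\R^3)$ with gradient in $L^2$. Let $c_\xi\in\dot H^1_\sigma$ minimize $\|\nabla c\|_2$ subject to $D(\xi+c)=0$ in $B_r$. A competitor is obtained by subtracting a rigid motion from $-\xi$, using Korn's inequality, and extending the result to a divergence-free field supported in $B_{2r}$ \cite[Section III.3]{Gal}. By scaling, $\|\nabla c_\xi\|_2\lesssim r^{3/2}[\xi]$.

The field $c_\xi$ is linear in $\xi$, and it is orthogonal in $\dot H^1_\sigma$ to all fields that are rigid in $B_r$. For $\psi\in\dot H^1_\sigma$, the field $\psi+c_\psi$ is one of these. Therefore
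\[
\Big|\int\nabla c_\xi:\nabla\psi\Big|=\Big|\int\nabla c_\xi:\nabla c_\psi\Big|\lesssim r^{3/2}[\xi]\,\|D\psi\|_{L^2(B_r)}.
\]
The Riesz theorem in the closure of $\{D\psi|_{B_r}\}$ gives a symmetric trace-free $F_\xi\in L^2(B_r)$, linear in $\xi$, with
\begin{equation}\label{F}
\int\nabla c_\xi:\nabla\psi=\int_{B_r}F_\xi:\nabla\psi\quad(\psi\in\dot H^1_\sigma),\qquad \|F_\xi\|_1\lesssim r^3[\xi].
\end{equation}
Thus $c_\xi$ is the Stokes flow driven by $-\dv F_\xi$. It is biharmonic outside $\overline{B_r}$. The gradient of the Oseen tensor is homogeneous of degree $-2$, so
\begin{equation}\label{decay}
|c_\xi(y)|\lesssim r^3|y|^{-2}[\xi]\qquad\text{for }|y|\ge2r.
\end{equation}

For $\xi=Ay$ the minimizer is the classical straining solution \cite[Chapter 2]{GM}. When $r=1$, it equals $-Ay$ in $B_1$ and
\[
-\frac{Ay}{|y|^5}-\frac52(y\cdot Ay)\,y\Big(\frac1{|y|^5}-\frac1{|y|^7}\Big)
\]
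outside, with pressure $-5(y\cdot Ay)|y|^{-5}$. Its exterior traction is $3An$, which has zero total force and torque. The interior and exterior contributions to $2\int|Dc_{Ay}|^2$ are $2|B_r||A|^2$ and $3|B_r||A|^2$. Hence $\|\nabla c_{Ay}\|_2^2=5|B_r||A|^2$. Polarizing this identity and taking $\psi=c_{A'y}$ in \eqref{F}, we obtain
\begin{equation}\label{five}
-\int F_{Ay}=5|B_r|A.
\end{equation}

\textbf{Localization.} Choose a radial $\zeta\in C_c^\infty(B_{1/2})$ with $\int\zeta=1$ and $\int|y|^2\zeta=0$, and let $\zeta_d=d^{-3}\zeta(\cdot/d)$. The mean over $\partial B_s(y)$ of a function $f$ that is biharmonic near $\overline{B_s(y)}$ equals $f(y)+s^2\Delta f(y)/6$. It follows that $\zeta_d*c_\xi=c_\xi$ for $|y|>r+d/2$. The Oseen representation also gives
\begin{equation}\label{smooth}
\|\nabla^k(\zeta_d*c_\xi)\|_\infty\lesssim r^3d^{-2-k}[\xi].
\end{equation}
In particular $[\zeta_d*c_\xi]\lesssim\phi[\xi]$. For small $\varepsilon_*$, a Neumann series therefore yields $\xi'$, linear in $\xi$, such that
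\[
\xi'+\zeta_d*c_{\xi'}=\xi\ \text{ in }B_r,\qquad[\xi'-\xi]\lesssim\phi[\xi].
\]
Define
\[
\cK\xi=c_{\xi'}-\zeta_d*c_{\xi'},\qquad \cG\xi=-\zeta_d*F_{\xi'}.
\]
Both vanish for $|y|>r+d/2$. In $B_r$, the field $\xi+\cK\xi=\xi'+c_{\xi'}$ is rigid. Extend $\psi$ from (1) to an element of $\dot H^1_\sigma$, and test \eqref{F} for $\xi'$ with $\psi-\zeta_d*\psi$. Since $F_{\xi'}:\nabla\psi=0$, this proves (1). The gradient bound in (2) follows from that for $c_{\xi'}$. For the other bounds in (2), use the Sobolev and H\"older inequalities in $B_{2r}$, and use \eqref{decay} and \eqref{smooth} in $B_d\setminus B_{2r}$. Finally, (3) and (4) follow from the $L^1$ bound in \eqref{F} and from \eqref{five}.
\end{proof}

\subsection{Test functions on the current domain}
Suppose that $\sep X\ge2d$, so that the balls $B_d(x_i)$ are disjoint. For a divergence-free $\xi\in H^1(\T)$, let $\cK_i\xi$, $\cG_i\xi$ and $[\xi]_i$ denote the objects above, centered at $x_i$. Put
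\[
R_X\xi=\xi+\sum_i\cK_i\xi,\qquad G_X\xi=\sum_i\cG_i\xi.
\]
By Lemma~\ref{cell}, $R_X$ is a projection onto $\cV(X)$, and
\begin{equation}\label{exact}
\int_{\T}\nabla R_X\xi:\nabla\psi=\int_{\T}(\nabla\xi+G_X\xi):\nabla\psi\qquad\text{for all }\psi\in\cV(X).
\end{equation}

\section{Lie splitting and ALE mapping}

\subsection{The ALE derivative}
For a Lipschitz path with $\sep X\ge2d$, we define the ALE velocity
\begin{equation}\label{s}
\mathbf s(t,x)=\tfrac12\sum_i\curl\big(\chi(x-x_i)\,\dot x_i\times(x-x_i)\big).
\end{equation}
It is divergence-free and equals $\dot x_i$ near $B_i$. Its flow preserves volume and translates each particle. Near $B_i$ the ALE derivative $\partial_t+\mathbf s\cdot\nabla$ is
\[
\partial_t^i:=\partial_t+\dot x_i\cdot\nabla.
\]
The operator $\partial_t^i$ preserves the divergence constraint. Because $\cK$ and $\cG$ are fixed linear maps, we have, for divergence-free $\xi$ that is Lipschitz in time with values in $H^2$,
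\begin{equation}\label{commute}
\partial_t^i(\cK_i\xi)=\cK_i(\partial_t^i\xi),\qquad \partial_t^i(\cG_i\xi)=\cG_i(\partial_t^i\xi).
\end{equation}

\subsection{The splitting scheme}
We now adapt the scheme of \cite{CGM} to a fixed number of particles.

\begin{prop}\label{local}
Let $X^0$ be any configuration with $\sep X^0\ge3d$, and let $u_0\in\cV(X^0)$ satisfy $\|u_0\|_2\le E$, where $E>0$. Then a weak solution exists on $[0,\tau_0]$, with $\tau_0=d|B_r|^{1/2}/(2E)$.
\end{prop}

\begin{proof}
In this proof only, constants may depend on $N$, $r$ and $u_0$. Divide $[0,\tau_0]$ into steps of length $\dt$, and put $t_n=n\dt$ and $u^0=u_0$.

\textbf{The structure subproblem.} On $[t_n,t_{n+1}]$, move $x_i$ with the constant velocity $|B_r|^{-1}\int_{B_r(x_i^n)}u^n$. This defines a path $X_{\dt}$ and $X^{n+1}=X_{\dt}(t_{n+1})$. Let $\cA^n$ be the flow of \eqref{s} from $t_n$ to $t_{n+1}$. Set $\mathbf s^n=\mathbf s(t_n+)$ and $\hat u^n=u^n\circ(\cA^n)^{-1}$.

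\textbf{The fluid subproblem.} Find $u^{n+1}\in\cV(X^{n+1})$ such that
\[
\int_{\T}\Big[\frac{u^{n+1}-\hat u^n}{\dt}\cdot\psi+\big((u^n-\mathbf s^n)\cdot\nabla u^{n+1}\big)\cdot\psi+\nabla u^{n+1}:\nabla\psi\Big]=0\qquad\forall\psi\in\cV(X^{n+1}).
\]
The convective form is skew-symmetric, so the Lax--Milgram lemma applies. Since $\cA^n$ preserves volume,
\begin{equation}\label{discE}
\|u^{n+1}\|_2^2+\|u^{n+1}-\hat u^n\|_2^2+2\dt\|\nabla u^{n+1}\|_2^2=\|u^n\|_2^2.
\end{equation}
By induction, the particle speeds are at most $|B_r|^{-1/2}E$ and $\sep X_{\dt}\ge2d$ on $[0,\tau_0]$. Let $u_{\dt}=u^{n+1}$ and $R_{\dt}=R_{X^{n+1}}$ on $(t_n,t_{n+1}]$. Along a subsequence, $X_{\dt}\to X$ uniformly, and $u_{\dt}\rightharpoonup u$ weakly in $L^2(0,\tau_0;H^1)$ and weakly* in $L^\infty(0,\tau_0;L^2)$. The limit satisfies $u(t)\in\cV(X(t))$ for almost every $t$.

\textbf{Strong convergence.} For $\psi^n\in\cV(X^n)$, the fluid subproblem gives
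\begin{align}\label{discW}
(u^{n+1},\psi^{n+1})-(u^n,\psi^n)&=(u^n,\psi^{n+1}\circ\cA^n-\psi^n)\\
&\quad+\dt\int_{\T}\big[u^{n+1}\cdot\big((u^n-\mathbf s^n)\cdot\nabla\psi^{n+1}\big)-\nabla u^{n+1}:\nabla\psi^{n+1}\big].\notag
\end{align}
Take $\psi^n=R_{X^n}\xi$, with $\xi$ smooth and divergence-free. These fields are bounded in $H^1$, and \eqref{commute} implies $\|\psi^{n+1}\circ\cA^n-\psi^n\|_2\le C\dt$. The right-hand side of \eqref{discW} is thus bounded in absolute value by $C\dt(1+\|\nabla u^n\|_2+\|\nabla u^{n+1}\|_2)^{3/2}$. By \eqref{discE} and the Arzel\`a--Ascoli theorem, $(u_{\dt},R_{\dt}\xi)\to(u,R_X\xi)$ in $L^2(0,\tau_0)$.

Let $P_m$ be the projection onto Fourier modes of length at most $m$. It commutes with translations, and $\cK$ is compact from $H^1$ to $L^2$. Hence $\|R_X(I-P_m)\xi\|_2\le\epsilon_m\|\xi\|_{H^1}$, where $\epsilon_m\to0$ independently of $X$. Let $(\xi_k)$ be an $L^2$-orthonormal basis of the divergence-free fields in the range of $P_m$. Since $R_{\dt}u_{\dt}=u_{\dt}$,
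\[
\int_0^{\tau_0}\|u_{\dt}\|_2^2=\sum_k\int_0^{\tau_0}(u_{\dt},R_{\dt}\xi_k)(u_{\dt},\xi_k)+O(\epsilon_m).
\]
The same formula holds for $u$ and $R_X$. In each product one factor converges strongly and the other weakly. Letting $\dt\to0$ and then $m\to\infty$, we obtain convergence of the norms. Therefore $u_{\dt}\to u$ in $L^2((0,\tau_0)\times\T)$, and the shifts $u_{\dt}(\cdot-\dt)$ have the same limit.

\textbf{Passing to the limit.} The equation for $\dot x_i$ follows. Along a further subsequence, $u_{\dt}(t)\to u(t)$ in $L^2$ for almost every $t$, and \eqref{discE} gives \eqref{energy} at these times. For $\psi$ as in Definition~\ref{def} and small $\dt$, the fields $\psi^n=\psi(\min\{t_n,t\})$ belong to $\cV(X^n)$ up to the first node $t_n\ge t$. We have
\[
\psi^{n+1}\circ\cA^n-\psi^n=\dt\,(\partial_t\psi+\mathbf s^n\cdot\nabla\psi)(t_n)+O(\dt^2),
\]
except in the last step, where the error is $O(\dt)$. Sum \eqref{discW} over $n$. The two terms containing $\mathbf s^n$ cancel in the limit, and we obtain \eqref{weak}.
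\end{proof}

\section{Approximate solutions}\label{sec:approx}

From now until the end of Section~\ref{sec:relative}, Assumptions~\ref{A1}--\ref{A3} hold, and $(u,X)$ is \emph{any} weak solution on $[0,\tau]$, $\tau\le T$, such that
\begin{equation}\label{boot}
\sep X(t)\ge2d\qquad\text{for }0\le t\le\tau.
\end{equation}
Given this path $X$, we solve on the whole torus the fluid subproblem
\begin{equation}\label{V}
\partial_tV+V\cdot\nabla V+\nabla P=\dv(\nabla V+G),\qquad \dv V=0,\qquad G=G_{X(t)}V.
\end{equation}
Its initial value is $V_0=U_0+Z_0$, where $Z_0$ has mean zero and solves
\begin{equation}\label{Z0}
-\Delta Z_0=\PP\dv G_{X^0}(U_0+Z_0).
\end{equation}

\begin{prop}\label{background}
Problem \eqref{V}--\eqref{Z0} has a solution $V$ that belongs to $W^{2,\infty}(0,\tau;H^k)$ for every $k$. Let $Z=V-U$, and put $m_0=1$, $m_1=\log N$, and $m_k=d^{1-k}$ for $k\ge2$. Then, uniformly on $[0,\tau]$,
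\begin{equation}\label{Zk}
\|\nabla V\|_\infty\le L,\qquad\|Z\|_{W^{k,\infty}}\lesssim\phi\,m_k,\qquad \|\nabla^kG\|_\infty\lesssim\phi\,d^{-k}.
\end{equation}
Furthermore,
\begin{equation}\label{ZE}
\|\nabla Z_0\|_2+\|\nabla Z\|_{L^2(0,\tau;L^2)}\lesssim\phi.
\end{equation}
\end{prop}

\begin{proof}
We use the estimate
\[
\|\nabla^ke^{s\Delta}\PP\dv F\|_\infty\lesssim s^{-(k+1)/2}e^{-s}\|F\|_\infty.
\]
For $s\le1$ it follows from the integrability of the derivatives of the Oseen kernel \cite[Chapter 11]{LR}, and for $s\ge1$ from the Fourier series. By Lemma~\ref{cell}(3), $\|\nabla^kG_X\xi\|_\infty\lesssim\phi d^{-k}\|\nabla\xi\|_\infty$. Placing the derivatives on either the kernel or the stress, we find
\begin{equation}\label{kernel}
\|\nabla^ke^{s\Delta}\PP\dv G_X\xi\|_\infty\lesssim\phi\|\nabla\xi\|_\infty\,e^{-s}\min\{s^{-(k+1)/2},s^{-1/2}d^{-k}\}.
\end{equation}
The integral of the right-hand side over $s>0$ is $O(\phi m_k\|\nabla\xi\|_\infty)$.

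Equation \eqref{Z0} reads $Z_0=\int_0^\infty e^{s\Delta}\PP\dv G_{X^0}(U_0+Z_0)\,ds$. Since $\phi m_1\le\varepsilon_*$, the right-hand side is a contraction on divergence-free fields in $W^{1,\infty}$. Its fixed point satisfies $\|Z_0\|_{W^{k,\infty}}\lesssim\phi m_k$ for all $k$.

For fixed $N$, the operator $G_{X(t)}$ is bounded from $H^1$ to every $H^k$, and it is Lipschitz in $t$ as an operator from $H^2$ to $H^k$. Picard iteration therefore gives a local, spatially smooth solution of
\[
Z(t)=e^{t\Delta}Z_0+\int_0^te^{(t-s)\Delta}\PP\dv\big(G-V\otimes V+U\otimes U\big)(s)\,ds.
\]
As long as $\|Z\|_{W^{1,\infty}}\le1$, we have $\|\nabla V\|_\infty\le L$. The product estimate $\|fg\|_{W^{k,\infty}}\lesssim\|f\|_\infty\|g\|_{W^{k,\infty}}+\|g\|_\infty\|f\|_{W^{k,\infty}}$ and \eqref{kernel} then give
\[
\|Z(t)\|_{W^{k,\infty}}\lesssim\phi m_k+\int_0^t(t-s)^{-1/2}\|Z(s)\|_{W^{k,\infty}}\,ds.
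\]
Iterating once and applying Gronwall's inequality proves \eqref{Zk}. For small $\varepsilon_*$, the case $k=1$ gives $\|Z\|_{W^{1,\infty}}\le1/2$. The solution and the bounds therefore extend to $[0,\tau]$. The time regularity follows from the equation. Testing \eqref{Z0} with $Z_0$, and the equation for $Z$ with $Z$, gives \eqref{ZE}.
\end{proof}

Our approximate solution and its error are
\[
\ut=R_XV=V+K,\qquad K=\sum_iK_i,\qquad K_i=\cK_iV,\qquad w=u-\ut.
\]
Each $K_i$ is divergence-free and compactly supported in a ball, so it has mean zero. By \eqref{exact} and \eqref{Z0}, $\int\nabla(\ut(0)-U_0):\nabla\psi=0$ for all $\psi\in\cV(X^0)$. Hence $\ut(0)=\Pi_{X^0}U_0$, and the initial error has $L^2$ norm $\gamma$. Lemma~\ref{cell}(2) also gives
\begin{equation}\label{Kp}
\|K\|_p\lesssim N^{1/p}r^3d^{3/p-2}\lesssim\phi d\qquad(1\le p<3/2).
\end{equation}

\section{Uniform energy estimates}

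Let $e_i$ be the mean of $w$ over $B_i$, and put
\[
M=\|\nabla w\|_2^2+d^{-2}\|w\|_2^2.
\]
H\"older's inequality gives $r|e_i|^2\lesssim\|w\|_{L^6(B_i)}^2$. By the Sobolev inequality on $\T$, and on the disjoint balls $B_d(x_i)$,
\begin{equation}\label{ei}
r\max_i|e_i|^2\lesssim\|w\|_{H^1}^2,\qquad r\sum_i|e_i|^2\lesssim M.
\end{equation}
The velocity $\dot x_i$ is the mean of $V+K_i+w$ over $B_i$, and the mean of $K_i$ there is $O(r)$ by Lemma~\ref{cell}(2). Consequently,
\begin{equation}\label{slip}
|\dot x_i-V(t,x)|\lesssim|x-x_i|+r+|e_i|.
\end{equation}

\subsection{Estimate of the ALE derivative}
By \eqref{commute}, the ALE derivatives of the near fields are controlled by
\[
J(t)=\sum_i\int_{B_i}|\nabla\partial_t^iV|^2.
\]
We prove two bounds for $J$. One will exclude collisions, and the other will give the accuracy needed for Einstein's coefficient. Neither involves the particle accelerations, for which we have no estimate.

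\begin{prop}\label{ALE}
Let $b=\min\{1,\phi+\phi^3d^{-4}\}$. Then $\int_0^tJ\lesssim b+\int_0^tM$ for all $t\le\tau$.
\end{prop}

\begin{proof}
Put $\Dt=\partial_t+V\cdot\nabla$ and $Y=\Dt V$, so that $\partial_t^iV=Y+(\dot x_i-V)\cdot\nabla V$. By \eqref{Zk}, $\|\nabla^2V\|_\infty\lesssim1/d$. Thus \eqref{slip} gives $|\nabla\partial_t^iV-\nabla Y|\lesssim1+|e_i|/d$ in $B_i$. With \eqref{ei}, this yields
\begin{equation}\label{JY}
J\lesssim\sum_i\int_{B_i}|\nabla Y|^2+\phi+M.
\end{equation}

\textbf{The bound by $1$.} Normalize $P$ to have mean zero, and let $\Sigma=\nabla V+G-PI$. Then $Y=\dv\Sigma$. Since $\Delta P=\dv\dv(G-V\otimes V)$, we have $\|P\|_2+\|\Sigma\|_2\lesssim1$. The commutation rule $\Dt\partial_bf=\partial_b\Dt f-\partial_c(f\,\partial_bV_c)$ gives
\[
\Dt Y=\dv\big(\Dt\Sigma-\Sigma\,\nabla V^T\big),\qquad \Dt\nabla V=\nabla Y-(\nabla V)^2,\qquad \theta:=\dv Y=\tr\big((\nabla V)^2\big).
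\]
The fields $Y,G,P$ are Lipschitz in time with values in every $H^k$, so we may test the first identity with $Y$. We write the pressure term as $\int\theta\,\Dt P=\frac{d}{dt}\int\theta P-\int P\,\Dt\theta$ and obtain
\[
\frac{d}{dt}\Big(\frac12\|Y\|_2^2-\int\theta P\Big)+\|\nabla Y\|_2^2
=\int\nabla Y:\big((\nabla V)^2+\Sigma\,\nabla V^T-\Dt G\big)-\int P\,\Dt\theta.
\]
Here $|\int\theta P|\lesssim1$ and $|\Dt\theta|\lesssim|\nabla Y|+1$. The choice \eqref{Z0} gives
\[
\PP Y(0)=\Delta U_0,\qquad (I-\PP)Y(0)=(I-\PP)(V_0\cdot\nabla V_0),
\]
so that $\|Y(0)\|_2\lesssim1$. It follows that
\begin{equation}\label{hoff}
\int_0^t\|\nabla Y\|_2^2\lesssim1+\int_0^t\|\Dt G\|_2^2.
\end{equation}
By \eqref{commute}, in $B_d(x_i)$ we have $\Dt G=\cG_i(\partial_t^iV)+(V-\dot x_i)\cdot\nabla G$. Lemma~\ref{cell}(3), \eqref{slip} and \eqref{ei} imply
\[
\|\Dt G\|_2^2\lesssim\phi^2d^3\sum_i\big([\partial_t^iV]_i^2+1+d^{-2}|e_i|^2\big)\lesssim\phi J+\phi^2+\phi^{5/3}M.
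\]
Together with \eqref{JY} and \eqref{hoff}, this gives $\int_0^tJ\lesssim1+\phi\int_0^tJ+\int_0^tM$. For fixed $N$ the function $J$ is bounded, so the middle term can be absorbed when $\varepsilon_*$ is small.

\textbf{The bound by $\phi+\phi^3d^{-4}$.} The embedding $H^2\subset L^\infty$, rescaled to the balls $B_d(x_i)$, gives
\begin{equation}\label{sample}
\sum_i\int_{B_i}|f|^2\lesssim\phi\sum_{k=0}^2d^{2k}\|\nabla^kf\|_2^2.
\end{equation}
The field $Y_U=\partial_tU+U\cdot\nabla U$ is smooth, and
\[
Y-Y_U=\Delta Z+\PP\dv G+(I-\PP)\dv(V\otimes V-U\otimes U).
\]
By \eqref{Zk}, $\|\nabla^{k+1}(Y-Y_U)\|_2\lesssim\phi d^{-k-2}$. Applying \eqref{sample} to $f=\nabla Y$ gives $\sum_i\int_{B_i}|\nabla Y|^2\lesssim\phi+\phi^3d^{-4}$. We conclude by \eqref{JY}.
\end{proof}

\subsection{The relative energy}\label{sec:relative}

\begin{theorem}[Uniform energy estimate]\label{unif}
Under \eqref{boot},
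\[
\|w\|_{L^\infty(0,\tau;L^2)}+\|w\|_{L^2(0,\tau;H^1)}\lesssim\gamma+\min\big\{(r^3d)^{1/2},\ \phi(\phi+d^2)\big\}.
\]
\end{theorem}

\begin{proof}
By \eqref{commute} and Lemma~\ref{density}, we may take $\psi=\ut$ in \eqref{weak}. Subtract the result from \eqref{energy} and add the identity $\frac12\|\ut\|_2^2\big|_0^t=\int_0^t\int\ut\cdot(\partial_t\ut+u\cdot\nabla\ut)$. For almost every $t$ we get
\begin{equation}\label{rel}
\tfrac12\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\le\tfrac12\gamma^2-\int_0^t\mathcal R,\qquad
\mathcal R=\int\big[(\partial_t\ut+u\cdot\nabla\ut)\cdot w+\nabla\ut:\nabla w\big].
\end{equation}
Since $w\in\cV(X)$, equations \eqref{exact} and \eqref{V} show that $\int\nabla\ut:\nabla w=-\int(\partial_tV+V\cdot\nabla V)\cdot w$. We insert $\partial_tK_i=\cK_i(\partial_t^iV)-\dot x_i\cdot\nabla K_i$ and find
\begin{equation}\label{res}
\mathcal R=\int(w\cdot\nabla\ut)\cdot w+\sum_i\int\cK_i(\partial_t^iV)\cdot w-\sum_i\int T_i:\nabla w,
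\end{equation}
where
\[
T_i=K_i\otimes(V-\dot x_i)+(V-\dot x_i)\otimes K_i+K_i\otimes K_i.
\]
We estimate the three terms using Lemma~\ref{cell}(2).

The first term is bounded in absolute value by
\[
L\|w\|_2^2+\sum_i\|\nabla K_i\|_2\|w\|_{L^4(B_d(x_i))}^2\lesssim\|w\|_2^2+r^{3/2}d^{1/2}M\lesssim\|w\|_2^2+\phi^{1/2}\|\nabla w\|_2^2.
\]
In the second term, $\cK_i(\partial_t^iV)$ has mean zero, so we may subtract from $w$ its mean $\bar w_i$ over $B_d(x_i)$. The Hardy and Poincar\'e inequalities give
\[
\big\|(w-\bar w_i)/|x-x_i|\big\|_{L^2(B_d(x_i))}\lesssim\|\nabla w\|_{L^2(B_d(x_i))}.
\]
Hence
\[
\Big|\sum_i\int\cK_i(\partial_t^iV)\cdot w\Big|\lesssim\Big(r^6d\sum_i[\partial_t^iV]_i^2\Big)^{1/2}\|\nabla w\|_2\lesssim(r^3d\,J)^{1/2}\|\nabla w\|_2.
\]
For the third term, the $T_i$ have disjoint supports, and \eqref{slip} and \eqref{ei} yield
\[
\sum_i\|T_i\|_2^2\lesssim Nr^6d+r^5\sum_i|e_i|^2+Nr^7\lesssim r^3d\,(\phi+M).
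\]

We insert these bounds into \eqref{rel} and use Young's inequality and Proposition~\ref{ALE}. Since $\phi\le b$ and $r^3d\,M\lesssim\phi\|w\|_{H^1}^2$, we obtain
\[
\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\lesssim\gamma^2+r^3d\,b+\int_0^t\|w\|_2^2+\phi^{1/2}\int_0^t\|\nabla w\|_2^2.
\]
Absorb the last term and apply Gronwall's inequality. The assertion follows because $r^3d\sim\phi d^4$, and hence $r^3d\,b\lesssim\min\{r^3d,\phi^2d^4+\phi^4\}$.
\end{proof}

\subsection{Separation of the particles}
We can now remove the hypothesis \eqref{boot}. Let $\Phi_t$ be the flow of $U$.

\begin{prop}\label{sep}
Every weak solution on $[0,\tau]$, $\tau\le T$, satisfies
\[
\sep X(t)\ge3d,\qquad\max_i|x_i(t)-\Phi_t(x_i^0)|\lesssim\phi+d\qquad(0\le t\le\tau).
\]
Moreover, a weak solution exists on $[0,T]$.
\end{prop}

\begin{proof}
We have $\sep X^0\ge4e^{LT}d$. Let $[0,\tau']$ be the largest subinterval of $[0,\tau]$ starting at $0$ on which $\sep X\ge2d$. On this interval, \eqref{slip}, \eqref{ei}, Theorem~\ref{unif} and Assumption~\ref{A3} give, for every $i$,
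\begin{equation}\label{drift}
\int_0^{\tau'}|\dot x_i-V(t,x_i)|\,dt\lesssim r+r^{-1/2}\big(\gamma+(r^3d)^{1/2}\big)\lesssim(\phi^{1/3}+\varepsilon_*)\,d.
\end{equation}
For small $\varepsilon_*$ the left-hand side is at most $d/2$. Since $\|\nabla V\|_\infty\le L$,
\[
\frac{d}{dt}|x_i-x_j|\ge-L|x_i-x_j|-|\dot x_i-V(t,x_i)|-|\dot x_j-V(t,x_j)|.
\]
Therefore $\sep X(t)\ge e^{-LT}\sep X^0-d\ge3d$ on $[0,\tau']$, and continuity forces $\tau'=\tau$. The comparison with $\Phi_t$ follows from \eqref{drift}, the bound $\|V-U\|_\infty\lesssim\phi$, and Gronwall's inequality.

For existence, apply Proposition~\ref{local} with $E=1+\|u_0\|_2$. Restart at a time $t$ in the second half of the interval just constructed at which the conditions of Definition~\ref{def} hold. If $t\le T$, then $\sep X(t)\ge3d$ and $\|u(t)\|_2\le E$, so Proposition~\ref{local} applies with the same $\tau_0$. The concatenation is again a weak solution. We reach $T$ in finitely many steps.
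\end{proof}

\section{The limiting problem and the main result}\label{sec:limit}

\subsection{The limiting problem}
Einstein's law predicts the system
\begin{equation}\label{einstein}
\begin{gathered}
\partial_tu_E+u_E\cdot\nabla u_E+\nabla p_E=\dv\big(2(1+\tfrac52\phi\rho_E)Du_E\big),\qquad\dv u_E=0,\\
\partial_t\rho_E+\dv(\rho_Eu_E)=0.
\end{gathered}
\end{equation}
To expand it in $\phi$, put $\rho(t)=\rho_0\circ\Phi_t^{-1}$. Let $U_1\in C([0,T];L^2)\cap L^2(0,T;H^1)$ be the divergence-free, mean-zero solution of the linear problem
\begin{equation}\label{U1}
\mathcal LU_1=5\,\PP\dv(\rho\,DU),\qquad-\Delta U_1(0)=5\,\PP\dv(\rho_0DU_0),
\end{equation}
where $\mathcal Lf=\partial_tf-\Delta f+\PP\dv(U\otimes f+f\otimes U)$. The field $U_1$ does not depend on $N$ or $r$.

If $f\in L^2(0,\tau;H^1)$ is divergence-free with mean zero and $\mathcal Lf=\PP\dv H$, then testing with $(-\Delta)^{-1}f$ gives
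\[
\tfrac12\tfrac{d}{dt}\|f\|_{\dot H^{-1}}^2+\|f\|_2^2\lesssim\big(\|f\|_{\dot H^{-1}}+\|H\|_{H^{-1}}\big)\|f\|_2.
\]
Consequently,
\begin{equation}\label{lin}
\|f\|_{L^2(0,\tau;L^2)}\lesssim\|f(0)\|_2+\|H\|_{L^2(0,\tau;H^{-1})}.
\end{equation}

\subsection{Identification of the stress}
Let $\mathcal W_2$ be the quadratic Wasserstein distance on $\T$, and set
\[
\varepsilon=\phi+N^{-1/3}+\mathcal W_2\Big(\frac1N\sum_i\delta_{x_i^0},\,\rho_0\Big).
\]
We use Loeper's inequality \cite{Loe}; see \cite{Pey} for manifolds with nonnegative Ricci curvature, which include $\T$. It states that for probability densities $\rho',\rho''\le\Lambda$ and $g\in H^1$,
\begin{equation}\label{loeper}
\Big|\int(\rho'-\rho'')g\Big|\le\Lambda^{1/2}\,\mathcal W_2(\rho',\rho'')\,\|\nabla g\|_2.
\end{equation}

\begin{lemma}\label{stress}
For every $t\le\tau$, the field $H=G-5\phi\rho\,DU$ satisfies $\|H(t)\|_{H^{-1}}\lesssim\phi\,(\varepsilon+\|\nabla Z(t)\|_2)$.
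\end{lemma}

\begin{proof}
Let $g$ be a matrix field with $\|g\|_{H^1}\le1$, and let $g_i$ be its mean over $B_d(x_i)$. Then $N^{-1}\sum_i|g_i|^2\lesssim1$. Since $\|G\|_2\lesssim\phi$, Poincar\'e's inequality gives
\[
\int G:g=\sum_i\Big(\int\cG_iV\Big):g_i+O(\phi d).
\]
By Lemma~\ref{cell}(4) with $A=DU(t,x_i)$,
\[
\int\cG_iV=5|B_r|\,DU(t,x_i)+O\big(r^3(r+\phi+[Z]_i)\big).
\]
By \eqref{sample} and \eqref{Zk}, $N^{-1}\sum_i[Z]_i^2\lesssim\|\nabla Z\|_2^2+\phi^2$. Thus, with $\rho^d=(N|B_d|)^{-1}\sum_i\mathbf 1_{B_d(x_i)}$,
\[
\int G:g=5\phi\int\rho^d\,DU:g+O\big(\phi(d+\phi+\|\nabla Z\|_2)\big).
\]
The densities $\rho^d$ and $\rho$ are uniformly bounded. Proposition~\ref{sep} and the Lipschitz continuity of $\Phi_t$ give $\mathcal W_2(\rho^d(t),\rho(t))\lesssim\varepsilon$. By \eqref{loeper}, replacing $\rho^d$ by $\rho$ costs $O(\phi\varepsilon)$.
\end{proof}

\subsection{Passing to the limit}
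\textbf{The velocity.} The difference $f=Z-\phi U_1$ has mean zero and satisfies
\[
\mathcal Lf=\PP\dv(H-Z\otimes Z),\qquad-\Delta f(0)=\PP\dv H(0).
\]
By Lemma~\ref{stress} and \eqref{ZE}, both $\|H(0)\|_{H^{-1}}$ and $\|H\|_{L^2(0,\tau;H^{-1})}$ are $O(\phi\varepsilon)$. Also $\|Z\otimes Z\|_\infty\lesssim\phi^2$. Hence \eqref{lin} gives
\begin{equation}\label{fbound}
\|Z-\phi U_1\|_{L^2(0,\tau;L^2)}\lesssim\phi\varepsilon.
\end{equation}
Now write $u-U-\phi U_1=w+K+f$. By Theorem~\ref{unif}, \eqref{Kp} and \eqref{fbound}, this field is $O(\phi\varepsilon+\gamma)$ in $L^2(0,\tau;L^p)$ for $p<3/2$.

\textbf{The dissipation.} Apply \eqref{exact} with $\xi=V$ and $\psi=\ut+2w$. This gives
\[
\|\nabla u\|_2^2=\int(\nabla V+G):\nabla V+\int(\nabla V+G):\nabla K+2\int(\nabla V+G):\nabla w+\|\nabla w\|_2^2.
\]
We integrate in time. The last two terms contribute $O(\phi\varepsilon+\gamma)$ by Theorem~\ref{unif}. After an integration by parts, \eqref{Zk} and \eqref{Kp} bound the second term by $C(1+\phi/d)\phi d\lesssim\phi\varepsilon$. The first term equals
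\[
\|\nabla U\|_2^2-2(\Delta U,Z)+\int G:\nabla U+\int(\nabla Z+G):\nabla Z.
\]
By \eqref{fbound}, Lemma~\ref{stress} and \eqref{ZE}, its time integral is
\[
\int_0^\tau\!\!\int\big(|\nabla U|^2+2\phi\,\nabla U:\nabla U_1+5\phi\rho|DU|^2\big)+O(\phi\varepsilon).
\]
Up to $O(\phi^2)$, this integral is the dissipation of $U+\phi U_1$ in a fluid of viscosity $1+\frac52\phi\rho$.

Together with Proposition~\ref{sep}, these estimates establish the following theorem.

\begin{theorem}[\textbf{Main result}]\label{main}
Let $U$ be a smooth solution of the Navier--Stokes equations on $[0,T]\times\T$, let $\rho_0$ be a bounded probability density, and let $\lambda>0$. There are $\varepsilon_*,c>0$, depending only on $U,T,\lambda$, with the following property. Let $N\ge2$, $r>0$, $\phi=N|B_r|$ and $u_0\in\cV(X^0)$, and suppose that
\[
\sep X^0\ge\lambda N^{-1/3},\qquad\phi\log N\le\varepsilon_*,\qquad\gamma=\|u_0-\Pi_{X^0}U_0\|_2\le\varepsilon_*r^{1/2}N^{-1/3}.
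\]
Then problem \eqref{fluid}--\eqref{dyn} has a weak solution on $[0,T]$. Every weak solution on $[0,T]$ has the following properties, with $\varepsilon=\phi+N^{-1/3}+\mathcal W_2(N^{-1}\sum_i\delta_{x_i^0},\rho_0)$ and $U_1$ given by \eqref{U1}.
\begin{enumerate}
\item There are no collisions. For all $t\le T$,
\[
\sep X(t)\ge cN^{-1/3}>2r,\qquad\max_i|x_i(t)-\Phi_t(x_i^0)|\le C(\phi+N^{-1/3}).
\]
\item For $1\le p<3/2$,
\[
\|u-U-\phi U_1\|_{L^2(0,T;L^p)}\le C(\phi\varepsilon+\gamma).
\]
\item The dissipation satisfies
\[
\Big|\int_0^T\!\!\int_{\T}2|Du|^2-\int_0^T\!\!\int_{\T}2\big(1+\tfrac52\phi\rho\big)|D(U+\phi U_1)|^2\Big|\le C(\phi\varepsilon+\gamma).
\]
\end{enumerate}
The constant $C$ depends only on $U,T,\lambda,\|\rho_0\|_\infty$ and $p$.
\end{theorem}

\begin{cor}
In the setting of Theorem~\ref{main}, let $(\rho_E,u_E)$ be any distributional solution of \eqref{einstein} with initial data $(\rho_0,U_0+\phi U_1(0))$. Suppose that $0\le\rho_E\le\|\rho_0\|_\infty$, and that $u_E\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ satisfies the energy inequality. Then
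\[
\|u-u_E\|_{L^2(0,T;L^p)}\le C(\phi\varepsilon+\gamma)\qquad(1\le p<3/2).
\]
\end{cor}

\begin{proof}
Let $Z_E=u_E-U$. The computation leading to \eqref{rel} gives
\[
\tfrac12\|Z_E(t)\|_2^2+\int_0^t\|\nabla Z_E\|_2^2\le\tfrac12\phi^2\|U_1(0)\|_2^2-\int_0^t\!\!\int\big[(Z_E\cdot\nabla U)\cdot Z_E+5\phi\rho_EDU:DZ_E\big].
\]
Hence $Z_E=O(\phi)$ in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. Next, $(\partial_t+U\cdot\nabla)(\rho_E-\rho)=-\dv(\rho_EZ_E)$. Transport by $U$ is bounded on $H^{-1}$, so $\|\rho_E-\rho\|_{H^{-1}}\lesssim\phi$. Finally,
\[
\mathcal L(Z_E-\phi U_1)=\PP\dv\big(5\phi\rho_EDZ_E+5\phi(\rho_E-\rho)DU-Z_E\otimes Z_E\big).
\]
Since $\|Z_E\otimes Z_E\|_{6/5}\le\|Z_E\|_2\|Z_E\|_3$, the tensor on the right is $O(\phi^2)$ in $L^2(0,T;H^{-1})$. By \eqref{lin}, $u_E-U-\phi U_1=O(\phi^2)$ in $L^2(0,T;L^2)$. Now apply Theorem~\ref{main}(2).
\end{proof}

\begin{remark}
Take $u_0=\Pi_{X^0}U_0$, and let $N\to\infty$ with the initial empirical measures converging weakly to $\rho_0$. Then $\gamma=0$ and $\varepsilon\to0$. The errors are $o(\phi)$, so they are smaller than the Einstein correction. For particles that start on a cubic lattice, $\rho_0=1$, the error is $O(\phi^2+\phi N^{-1/3})$, and \eqref{einstein} is the Navier--Stokes system with constant viscosity $1+\frac52\phi$.
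\end{remark}

\section{Conclusions}

We derived Einstein's viscosity law from the moving boundary problem for rigid spheres in a three-dimensional Navier--Stokes fluid. The separation and dilution hypotheses are those used for Stokes dynamics in \cite{HS}. The result applies to every weak solution, although we prove neither its regularity nor its uniqueness. This is possible because the comparison field is built on the current domain of that solution and is differentiated in time along the motion of its particles.

The theorem is limited to identical, neutrally buoyant spheres, to well-prepared initial velocities, and to times at which the particle-free flow is smooth. We have not treated walls or sedimentation. The factor $\log N$ enters only through the Lipschitz bound in Proposition~\ref{background}. Our argument does not cover a small volume fraction that is independent of $N$.

\end{document}
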